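\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}
\allowdisplaybreaks[2]

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sn}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dv}{div}

\title[A Linear Curvature Gap]{A Linear Curvature Gap for Embedded Minimal Hypersurfaces in Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C24, 53C42, 58J50}
\keywords{Minimal hypersurface, Clifford hypersurface, Chern conjecture, second pinching problem, first eigenvalue}

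\begin{document}

\begin{abstract}
Let $M^n\subset\Sn^{n+1}(1)$ be a closed embedded minimal hypersurface which is neither an equator nor a Clifford hypersurface, and let $S$ be the squared norm of its second fundamental form. We prove that
$$
 \max_M S>\frac{3n}{2}
$$
for all sufficiently large $n$. We assume neither that $S$ is constant nor that $S\ge n$. It follows that in every dimension $\max_MS\ge(1+c)n$ with a universal constant $c>0$. This is the optimal order; the gaps known before did not grow with $n$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M^n\subset\Sn^{n+1}(1)$ be a closed connected minimal hypersurface with second fundamental form $h$, and put $S=|h|^2$ and $S_{\max}=\max_MS$. By Simons' identity~\cite{Simons},
\[
 \frac12\Delta S=|\nabla h|^2+S(n-S),
\]
the bound $S\le n$ forces $S\equiv0$ or $S\equiv n$. In the first case $M$ is an equator. In the second, by Chern, do Carmo and Kobayashi~\cite{CdCK} and Lawson~\cite{Lawson}, it is a Clifford hypersurface $\Sn^k(\sqrt{k/n})\times\Sn^{n-k}(\sqrt{(n-k)/n})$. We call $M$ \emph{standard} in these two cases. We ask how far above $n$ the curvature of a nonstandard embedded hypersurface must rise.

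This question belongs to the circle of problems around Chern's conjecture. When $S$ is constant and $S>n$, one expects $S\ge2n$. After the first estimate of Peng and Terng~\cite{PT1}, Suh and Yang~\cite{SY} obtained $S>10n/7$. Recently Cheng, Li, Wei and Yin~\cite{CLWY} reached $3n/2$, and Li, Xu, Xu and Zhao~\cite{LXXZ} reached $8n/5$. If $\tr h^3$ is constant as well, the bound $2n$ was proved by Ge, Tan, Yan and Zhang~\cite{GTYZ} and by Guan~\cite{Guan}.

When $S$ is allowed to vary, the stronger version of the conjecture predicts that $n\le S\le2n$ forces $S\equiv n$ or $S\equiv2n$; see~\cite{LXXZ}. Peng and Terng~\cite{PT2} proved in low dimensions that $n\le S\le n+\delta(n)$ implies $S\equiv n$. Ding and Xin~\cite{DX} extended this to all dimensions, with $\delta(n)=n/23$ for $n\ge6$. Xu and Xu~\cite{XX} then obtained $n/22$, and Lei, Xu and Xu~\cite{LXX} obtained $n/18$.

For immersions, the lower bound $S\ge n$ cannot be dropped from these theorems, because the rotational hypersurfaces of Otsuki~\cite{Otsuki} have $S_{\max}$ arbitrarily close to $n$. Those examples are not embedded. Cui and Wang~\cite{CuiWang} showed that for each $n\ge2$ there is $\delta_n>0$ such that every nonstandard \emph{embedded} hypersurface has $S_{\max}\ge n+\delta_n$. Li and Zhao~\cite{LZ} proved
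\[
 S_{\max}>n+2^{-40}n^{-8}\qquad(n\ge3)
\]
in this class, and announced the improvement $S_{\max}>n+10^{-6}$ in \cite[Remark~1.3]{LZ}. We show that the gap grows linearly with $n$. Below, $\lambda_1(M)$ is the first nonzero eigenvalue of $-\Delta$.

\begin{theorem}\label{thm:main}
There is $n_0$ such that every nonstandard closed embedded minimal hypersurface $M^n\subset\Sn^{n+1}(1)$ with $n\ge n_0$ satisfies
\begin{equation}\label{eq:main}
 S_{\max}>\frac{3n}{2}.
\end{equation}
Moreover, for every $\varepsilon>0$ there is $n_0(\varepsilon)$ such that, if $n\ge n_0(\varepsilon)$, then
\begin{equation}\label{eq:main-spectral}
 S_{\max}>n+\lambda_1(M)-\varepsilon n.
\end{equation}
\end{theorem}

Applying \cite{CuiWang} in the finitely many dimensions below $n_0$, we obtain the following.

\begin{corollary}\label{cor:linear}
There is a universal constant $c>0$ such that $S_{\max}\ge(1+c)n$ for every $n\ge2$ and every nonstandard closed embedded minimal hypersurface of $\Sn^{n+1}(1)$.
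\end{corollary}

The proof of Theorem~\ref{thm:main} uses a gap for the average of $S$.

\begin{theorem}\label{thm:average}
For every $\Lambda\ge1$ there are $c(\Lambda)>0$ and $n_1(\Lambda)$ with the following property. If $n\ge n_1(\Lambda)$ and $M^n\subset\Sn^{n+1}(1)$ is a nonstandard closed embedded minimal hypersurface with $S\le\Lambda n$, then
\[
 \frac1{|M|}\int_MS\ge\bigl(1+c(\Lambda)\bigr)n.
\]
In particular, the least eigenvalue of $-\Delta-S-n$ is at most $-(2+c(\Lambda))n$.
\end{theorem}

\begin{remark}
The order of the gap in Corollary~\ref{cor:linear} is optimal. In every even dimension $n\ge4$ there is an embedded minimal isoparametric hypersurface with four principal curvatures, and it has $S\equiv3n$.
\end{remark}

\begin{remark}
For embedded hypersurfaces of large dimension, Theorem~\ref{thm:main} raises the second pinching constant from $n/18$ to $n/2$ and removes the lower pinching hypothesis. It does not reach the conjectural threshold $2n$, and we do not compute $n_0$. By \eqref{eq:main-spectral}, Yau's conjecture $\lambda_1(M)=n$~\cite{Yau} would give $2n-o(n)$.
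\end{remark}

The proof has two parts, and both use the fact that the $n+2$ components of the unit normal are linearly independent solutions of $\Delta f+Sf=0$.

In the first part we show that $\Delta+S-n$ has an eigenvalue of size $o(n)$. For self-shrinkers the analogous operator annihilates the mean curvature~\cite{CM}; see~\cite{LZs} for pinching theorems in that setting. A minimal hypersurface carries no such function, and we use an entropy argument instead. If \eqref{eq:main-spectral} fails, the small eigenvalue must be the top one, so the average of $S$ is at most $n+o(n)$.

The second part excludes this situation. Ricci commutation and weighted forms of Simons' identity show that $\nabla S$ is an approximate eigenfunction with eigenvalue $n$. A small correction of it is exactly orthogonal to the components of the normal, which leave no room for another such eigenfunction. The idea of controlling moments of $S-n$ by a logarithmic Sobolev inequality appears in \cite[Remark~1.3]{LZ}.

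Section~\ref{sec:prelim} collects estimates that are uniform in the dimension. Section~\ref{sec:eigenvalue} states two integral inequalities and produces the small eigenvalue. Section~\ref{sec:proof} proves both theorems. The two integral inequalities are proved in Appendix~\ref{sec:appendix}.

\section{Geometric and analytic preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
From now on $M$ is closed, connected, embedded, minimal and not totally geodesic. Unless we say otherwise, we dilate the ambient sphere to radius $\sqrt n$. This divides $S$ and $\lambda_1$ by $n$, so Clifford hypersurfaces have $S=1$. We fix $\Lambda\ge1$, assume $S\le\Lambda$, and write
\[
 N=n+2,\qquad \sigma=S-1,\qquad f_k=\tr h^k.
\]
The letters $C$ and $c$ denote positive constants depending only on $\Lambda$, and never on $n$. The symbol $\int$ denotes the average over $M$, and $\|\cdot\|_p$ is the corresponding norm. Tensors carry the Hilbert--Schmidt norm $|\cdot|$. We write $|\cdot|_{\rm op}$ and $|\cdot|_*$ for the operator norm and the trace norm.

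Let $X$ be the position vector, $\nu$ the unit normal and $D$ the Euclidean derivative. Tangent vectors are regarded as elements of $\R^N$, and $\Delta$ acts componentwise on $\R^N$-valued functions. Then
\begin{equation}\label{eq:basic}
\begin{gathered}
 \nabla^2X=h\,\nu-\tfrac1n\,g\,X,\qquad D\nu=-h,\\
 \Delta X=-X,\qquad \Delta\nu=-S\nu,\qquad \Ric=(1-\tfrac1n)g-h^2.
\end{gathered}
\end{equation}
For a tangent field $Y$ and a function $\psi$, it follows that
\begin{equation}\label{eq:DY}
 |D(Y+\psi\nu)|^2=|\nabla Y-\psi h|^2+|hY+\nabla\psi|^2+\tfrac1n|Y|^2.
\end{equation}
Differentiating $D_kY=\nabla_kY+(hY)_k\nu-\frac1nY_kX$ once more for $Y=\nabla f$, and using $\dv h=0$ and the Ricci identity, we get
\begin{equation}\label{eq:gradient}
 \Delta(\nabla f)=\nabla\Delta f+(1-\tfrac2n)\nabla f-\tfrac2n(\Delta f)X
 +2\bigl(\ip h{\nabla^2f}\nu-h^2\nabla f\bigr).
\end{equation}
The last bracket equals $\dv(h\nabla f\otimes\nu)$, where the divergence is taken in the first factor.

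\subsection{The identities of Simons and Peng--Terng}
Choose a frame with $h_{ij}=\kappa_i\delta_{ij}$. The tensor $h_{ijk}=(\nabla_kh)_{ij}$ is symmetric. In our normalization the identities of \cite{Simons,PT1,PT2} read
\begin{align}
 \Delta h&=-\sigma h,\qquad \tfrac12\Delta S=|\nabla h|^2-\sigma-\sigma^2,\label{eq:simons}\\
 \tfrac12\Delta|\nabla h|^2&=|\nabla^2h|^2+(2+\tfrac3n-S)|\nabla h|^2
  -3\sum_{i,j,k}(\kappa_i^2-2\kappa_i\kappa_j)h_{ijk}^2-\tfrac32|\nabla S|^2,\label{eq:PT}\\
 h_{iijj}-h_{jjii}&=(\kappa_i-\kappa_j)(\tfrac1n+\kappa_i\kappa_j).\label{eq:ricci}
\end{align}
Since $|\nabla S|^2\le4S|\nabla h|^2$, identity \eqref{eq:PT} implies
\begin{equation}\label{eq:PTcrude}
 \tfrac12\Delta|\nabla h|^2\ge|\nabla^2h|^2-C_0|\nabla h|^2,\qquad C_0=C_0(\Lambda).
\end{equation}

Let $\mathcal L$ be the span of the components of $X$, and $\mathcal K$ the span of the components of $\nu$.

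\begin{lemma}\label{lem:basic}
We have $|\nabla h|\le C$ and $\dim\mathcal L=\dim\mathcal K=N$.
\end{lemma}
\begin{proof}
At a maximum of $|\nabla h|^2+(C_0+1)S$, formulas \eqref{eq:simons} and \eqref{eq:PTcrude} give $|\nabla h|^2\le(C_0+1)\Lambda^2$. This proves the first assertion.

Let $a\ne0$. The function $\ip Xa$ is not identically zero, because $M$ is not an equator. If $\ip\nu a\equiv0$, then $\nabla^2\ip Xa=-\frac1n\ip Xa\,g$. By Obata's theorem~\cite{Obata}, $M$ then has constant curvature $1/n$, so $h=0$ by \eqref{eq:basic}. This is excluded.
\end{proof}

\subsection{Consequences of embeddedness}
Choi and Wang~\cite{CW} proved that $\lambda_1\ge1/2$ in our normalization. Hence every scalar or vector-valued function satisfies
\begin{equation}\label{eq:poincare}
 \Bigl\|f-\int f\Bigr\|_2^2\le2\|Df\|_2^2.
\end{equation}

The normal exponential map of $M$ is injective up to the focal distance \cite[Proposition~2.1]{DSS}. As in \cite[Proposition~2.3]{LZ}, this gives a uniform collar. On the unit sphere put $r=1/(4\sqrt{\Lambda n})$. For $|t|\le r$, the map $x\mapsto\cos t\,x+\sin t\,\nu$ has principal stretches $\cos t-\kappa_i\sin t\in[\frac14,2]$. Its Jacobian $J$ is at most $1$. Minimality and the inequality $\log(1-s)\ge-s-s^2$ for $|s|\le\frac12$ give
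\[
 \log J\ge-nt^2-\Lambda n\tan^2t\ge-\tfrac5{16}.
\]
Thus $\frac12\le J\le1$ and $r|M|\le|\Sn^{n+1}|$. After the dilation, the collar has width $1/(4\sqrt\Lambda)$ on each side.

Write $\Ent f=\int f\log f-(\int f)\log\int f$.

\begin{lemma}\label{lem:LSI}
Every smooth positive function $f$ satisfies
\begin{equation}\label{eq:LSI}
 \Ent f\le\frac12\int\frac{|\nabla f|^2}{f}+C\int f.
\end{equation}
If $f\ge0$ is smooth and $\Delta f\ge-Kf$ with $K\ge0$, then for every $p\ge2$
\begin{equation}\label{eq:moments}
 \|f\|_p\le C(\Lambda,K,p)\|f\|_1.
\end{equation}
\end{lemma}
\begin{proof}
Brendle's inequality~\cite{Br22} states that on a closed $n$-dimensional submanifold $\Sigma$ of Euclidean space, with mean curvature vector $H$,
\[
 \int_\Sigma f\Bigl(\log f+n+\frac n2\log4\pi-|H|^2\Bigr)-\int_\Sigma\frac{|\nabla f|^2}f
 \le\Bigl(\int_\Sigma f\Bigr)\log\int_\Sigma f.
\]
Apply it to the copy of $M$ in the sphere of radius $\sqrt{2n}$, where $|H|^2=n/2$. This gives \eqref{eq:LSI} with $\log\Theta$ in place of $C$, where $\Theta=(n/2\pi e)^{n/2}|M|$ and $|M|$ is measured in the unit sphere. Stirling's formula gives $|\Sn^{n+1}|\le2\sqrt{\pi/n}\,(2\pi e/n)^{n/2}$. Therefore $\Theta\le8\sqrt{\pi\Lambda}$.

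The second assertion is a standard consequence, in the spirit of Gross~\cite{Gross}. By adding a small constant we may assume $f>0$, and we normalize $\int f^p=1$. Multiplying the differential inequality by $f^{p-1}$ gives $\int f^{p-2}|\nabla f|^2\le K/(p-1)$. Hence \eqref{eq:LSI} yields $\int f^p\log f^p\le C(\Lambda,K,p)$. By Jensen's inequality,
\[
 \log\int f=\log\int f^{1-p}f^p\ge-\frac{p-1}p\int f^p\log f^p\ge-C(\Lambda,K,p).\qedhere
\]
\end{proof}

The next lemma is needed only to pass from \eqref{eq:main-spectral} to \eqref{eq:main}. For other quantitative forms of the Choi--Wang argument, see \cite{DSS,Zhao}.

\begin{lemma}\label{lem:lambda}
If $n$ is large in terms of $\Lambda$, then $\lambda_1\ge\frac12+c$.
\end{lemma}
\begin{proof}
We may assume $\lambda_1<1$. Let $f$ be a first eigenfunction with $\|f\|_2=1$. Then $\int\nabla f=\int fX=0$.

Let $\Omega$ be a side of $M$ whose boundary second fundamental form satisfies $\int\mathrm{II}(\nabla f,\nabla f)\ge0$. Let $u$ be the harmonic extension of $f$ to $\Omega$, and let $G$ be its gradient, viewed as an $\R^N$-valued function. The ambient Ricci curvature is $1$, so Reilly's formula~\cite{Reilly} gives
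\[
 \int_\Omega|\nabla^2u|^2\le(2\lambda_1-1)\int_\Omega|G|^2.
\]
Comparing $u$ with a linear cutoff of $f$ in the collar shows that $\int_\Omega|G|^2\le C|M|$. Since $|DG|^2=|\nabla^2u|^2+|G|^2/n$, we obtain
\[
 \mathcal H:=\frac1{|M|}\int_\Omega|DG|^2\le C\bigl(2\lambda_1-1+\tfrac1n\bigr).
\]

Let $\bar G:M\to\R^N$ be the mean of $G$ along the normal segments of the collar in $\Omega$. Then $\|G|_M-\bar G\|_2^2+\|D\bar G\|_2^2\le C\mathcal H$. By \eqref{eq:poincare}, $\|G|_M-a\|_2^2\le C\mathcal H$ for some constant vector $a$. Consequently
\[
 \tfrac12\le\lambda_1=\int\ip{\nabla f}{G-a}\le C\sqrt{\mathcal H},
\]
and the lemma follows.
\end{proof}

\section{A small eigenvalue}\label{sec:eigenvalue}

\subsection{Two integral inequalities}
The first inequality comes from the two-point method of Andrews~\cite{Andrews} and Brendle~\cite{Br13,Br15}. The case $\phi=1$ is the bound for the average of $S$ conjectured by Perdomo~\cite{Perdomo}. We include a proof for completeness and claim no priority for it.

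\begin{proposition}\label{prop:twopoint}
Every smooth function $\phi$ on $M$ satisfies
\[
 \int\bigl(|\nabla\phi|^2+\sigma\phi^2\bigr)\ge0.
\]
\end{proposition}
\begin{proof}
See Subsection~\ref{subsec:twopoint}.
\end{proof}

By Lemma~\ref{lem:basic}, the space $\mathcal K$ has a basis $F_1,\dots,F_N$ with $\int F_iF_j=\delta_{ij}/N$. Put $F=(F_1,\dots,F_N)$, and let $V$ be the $N\times N$ matrix function with rows $\nabla F_i$. We have $\Delta F=-SF$. Integration by parts, Bochner's formula, and \eqref{eq:moments} applied to $|F|^2$ give
\begin{equation}\label{eq:Fbounds}
 \|F\|_2=1,\qquad \|F\|_4+\|V\|_2+\|\nabla^2F\|_2\le C.
\end{equation}
The second inequality says that the small singular values of $V$ carry a definite part of its norm.

\begin{proposition}\label{prop:entropy}
There is $c_0=c_0(\Lambda)>0$ such that, for every $b\ge1$ and all $n$ large in terms of $b$ and $\Lambda$,
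\[
 \int\ip V{(I+bVV^{\mathsf T})^{-1}V}\ge c_0.
\]
\end{proposition}
\begin{proof}
See Subsection~\ref{subsec:entropy}.
\end{proof}

\subsection{The spectrum near zero}

\begin{proposition}\label{prop:eigenvalue}
Let $\eta>0$. If $n$ is large in terms of $\eta$ and $\Lambda$, then $\Delta+\sigma$ has an eigenvalue in $[-2\eta,2\eta]$.
\end{proposition}
\begin{proof}
Suppose there is none. For large $n$, the spectrum of $\mathcal J=\Delta+\sigma+2/n$ then lies in
\[
 Z=\{z\le\Lambda:\ |z|\ge\eta\}.
\]
Applying \eqref{eq:gradient} to each $F_i$ gives $\mathcal JV=R$, where
\[
 R=F\otimes\bigl(\tfrac2nSX-\nabla S\bigr)+2\ip h{\nabla^2F}\otimes\nu-2Vh^2.
\]
The first two terms have rank at most one, and $|Vh^2|_*\le|V||h^2|$. By Lemma~\ref{lem:basic} and \eqref{eq:Fbounds},
\[
 \int|R|^2\le\int|R|_*^2\le C.
\]

Fix $\delta>0$. The function $e^z\mapsto1/z$ extends continuously to the compact set $\{0\}\cup e^Z$. Hence there is a polynomial $p$, depending only on $\delta,\eta,\Lambda$, with $|p(e^z)-1/z|\le\delta$ on $Z$. Put $V'=p(e^{\mathcal J})R$. The spectral theorem, applied to each entry, gives
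\[
 \|V-V'\|_2\le C\delta.
\]
The operator $e^{t\mathcal J}$ has a positive kernel, so $|e^{t\mathcal J}R|_*\le e^{t\mathcal J}|R|_*$ pointwise. Its norm on $L^2$ is at most $e^{t\Lambda}$. Therefore
\[
 \int|V'|_*\le C_1,\qquad C_1=C_1(\delta,\eta,\Lambda).
\]

If $V$ has singular values $s_i$, then $Q=(I+bVV^{\mathsf T})^{-1}V$ has singular values $s_i/(1+bs_i^2)$. Thus $|Q|\le|V|$ and $|Q|_{\rm op}\le b^{-1/2}$, and
\[
 \int\ip VQ=\int\ip{V-V'}Q+\int\ip{V'}Q\le C\delta+C_1b^{-1/2}.
\]
Choose first $\delta$ and then $b$ so that the right side is less than $c_0$. For large $n$ this contradicts Proposition~\ref{prop:entropy}.
\end{proof}

\section{Proof of the curvature gap}\label{sec:proof}

Suppose that Theorem~\ref{thm:average} fails for some $\Lambda$. Then there is a sequence of nonstandard hypersurfaces with $n\to\infty$, $S\le\Lambda$ and $\limsup\int\sigma\le0$. We omit the index of the sequence and pass to subsequences freely. Until the end of the proof of Theorem~\ref{thm:average}, all limits refer to this sequence, and constants may also depend on the sequence.

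Put
\[
 e=|\nabla h|^2+\sigma^2,\qquad \E=\int e.
\]
We have $\E>0$, since $S\equiv1$ would make $M$ a Clifford hypersurface. Proposition~\ref{prop:twopoint} with $\phi=1$ and \eqref{eq:simons} give
\begin{equation}\label{eq:mean}
 0\le\int\sigma=\int|\nabla h|^2-\int\sigma^2\le\E.
\end{equation}
Taking $\phi=1-t\sigma$ and using Lemma~\ref{lem:basic}, we get $2t\int\sigma^2\le\int\sigma+Ct^2$ for all $t>0$. Hence $\int\sigma^2\to0$, and then $\E\to0$ by \eqref{eq:mean}.

By \eqref{eq:simons} and \eqref{eq:PTcrude}, $\Delta e\ge-Ce$. Lemma~\ref{lem:LSI} and the integral of \eqref{eq:PTcrude} therefore give
\begin{equation}\label{eq:small}
 \|e\|_2\le C\E,\qquad \int|\nabla^2h|^2\le C\E.
\end{equation}
We shall use the following consequence repeatedly:
\begin{equation}\label{eq:rule}
 \|\psi\|_2\to0\quad\Longrightarrow\quad\int e|\psi|=o(\E).
\end{equation}
For example, multiplying the second identity in \eqref{eq:simons} by $\sigma$ and integrating gives
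\begin{equation}\label{eq:weighted}
 \int|\nabla S|^2=2\int\sigma^2+o(\E).
\end{equation}
Proposition~\ref{prop:twopoint} with $\phi=1-\sigma/2$ gives $\int\sigma\ge\int\sigma^2-\frac14\int|\nabla S|^2-o(\E)$. Together with \eqref{eq:mean} and \eqref{eq:weighted}, this yields
\begin{equation}\label{eq:threequarters}
 \int|\nabla h|^2\ge\frac34\int|\nabla S|^2-o(\E).
\end{equation}

\begin{lemma}\label{lem:shape}
Along a subsequence there is a constant $\gamma$ such that $\|h^2-\gamma h\|_4\to0$. Moreover,
\begin{equation}\label{eq:shape}
 \|h\nabla S\|_2^2=o(\E),\qquad \E\le2\|\nabla S\|_2^2+o(\E).
\end{equation}
\end{lemma}
\begin{proof}
Put $\Psi=Sf_4-f_3^2=|h\wedge h^2|^2$ and $\Phi=\Psi-S^3/n$. Since $\tr h=0$, Bessel's inequality gives $\Phi\ge0$. Squaring \eqref{eq:ricci} and summing, we find
\[
 \Phi+\frac{S\sigma^2}n=\sum_{i<j}(h_{iijj}-h_{jjii})^2\le2|\nabla^2h|^2.
\]
Thus $\int\Phi\le C\E$, and $\int|Sh^2-f_3h|^2=\int S\Psi\to0$. By \eqref{eq:poincare}, along a subsequence $\|f_3-\gamma\|_2\to0$ for some constant $\gamma$. Since $\|\sigma\|_2\to0$ and $h$ is bounded, the first assertion follows.

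\smallskip
\noindent\emph{Case 1: $\gamma=0$.}
Here $|h|_{\rm op}^2\le|h^2|\to0$ in $L^2$, so \eqref{eq:rule} gives the first estimate in \eqref{eq:shape}. Integrating \eqref{eq:PT} and using \eqref{eq:rule} again, we obtain
\[
 0\le\int|\nabla^2h|^2=-\int|\nabla h|^2+\frac32\int|\nabla S|^2+o(\E).
\]
With \eqref{eq:weighted}, this gives the second estimate.

\smallskip
\noindent\emph{Case 2: $\gamma\ne0$.}
Let $\Pi$ be the spectral projection of $h$ onto the eigenvalues with $|\kappa_i-\gamma|<|\gamma|/2$. Then $|h-\gamma\Pi|\le2|h^2-\gamma h|/|\gamma|$. Since $|h|\to1$ in measure, $m=\gamma^{-2}$ is an integer and $\Pi$ has rank $m$ outside a set of measure $o(1)$. On that set we replace $\Pi$ by any measurable field of orthogonal projections of rank $m$. We still have $\|h-\gamma\Pi\|_2\to0$.

The polynomial $\Phi$ is homogeneous of degree six in $h$, so \eqref{eq:simons} gives
\[
 \Delta\Phi=-6\sigma\Phi+\sum_k\Phi''_h(\nabla_kh,\nabla_kh).
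\]
Splitting $M$ according to whether $|\sigma|\le\delta$, we get $\int|\sigma|\Phi\le C\delta\E+C\delta^{-4}\E^2$ for every $\delta>0$. Hence $\int\sigma\Phi=o(\E)$. As quadratic forms for the Hilbert--Schmidt norm, $\Phi''_h$ and $\Psi''_{\gamma\Pi}$ differ by at most $C(|h-\gamma\Pi|+1/n)$.

For a symmetric matrix $K$, let $K'$ and $K''$ be its diagonal blocks on the image and the kernel of $\Pi$, and let $K'_0$ be the trace-free part of $K'$. At $h_0=\gamma\Pi$ we have $h_0\wedge h_0^2=0$ and $|h_0|=1$. Therefore
\[
 \Psi''_{h_0}(K,K)=2\bigl|h_0\wedge(h_0K+Kh_0-\gamma K)\bigr|^2
 =2\gamma^2\bigl(|K'_0|^2+|K''|^2\bigr).
\]
Integrating $\Delta\Phi$ and using \eqref{eq:rule}, we conclude that
\[
 \int\mathcal D=o(\E),\qquad
 \mathcal D:=\sum_k\bigl(|(\nabla_kh)'_0|^2+|(\nabla_kh)''|^2\bigr).
\]

Choose a frame in which $e_1,\dots,e_m$ span the image of $\Pi$, and put $\theta_k=\sum_{a\le m}h_{aak}$. We sort the components of $\nabla h$ by the number of their indices that exceed $m$.
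\begin{itemize}
\item Those with at least two such indices contribute at most $3\mathcal D$ to $|\nabla h|^2$.
\item Those with exactly one contribute $\frac3m\sum_{k>m}\theta_k^2+O(\mathcal D)$.
\item Those with none contribute $\frac1m\sum_{k\le m}\theta_k^2+O(\mathcal D)$.
\end{itemize}
Since $\nabla_kS=2\gamma\theta_k+O(|h-\gamma\Pi||\nabla_kh|)$ and $\gamma^2=1/m$, it follows that
\[
 \int|\nabla h|^2=\frac34\int|\nabla S|^2-\frac12\int|\Pi\nabla S|^2+o(\E).
\]
Comparison with \eqref{eq:threequarters} gives $\|\Pi\nabla S\|_2^2=o(\E)$. Both estimates in \eqref{eq:shape} now follow from \eqref{eq:rule} and \eqref{eq:weighted}.
\end{proof}

Write $\|\psi\|_{-1}^2=\int\psi\,(1-\Delta)^{-1}\psi$, and sum over components when $\psi$ is vector-valued. Then $\|\psi\|_{-1}\le\|\psi\|_2$ and $\|\dv Y\|_{-1}\le\|Y\|_2$.

\begin{lemma}\label{lem:coercive}
For large $n$, every smooth function $\phi$ orthogonal to $\mathcal K$ satisfies
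\[
 \|\phi\|_2\le C\|(\Delta+1)\phi\|_{-1}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1: the spectrum of $-\Delta$ on $\mathcal L^\perp$ stays away from $1$.}
Otherwise, along a subsequence there are $f\perp\mathcal L$ with $\|f\|_2=1$, $\Delta f=-\lambda f$ and $\lambda\to1$. Then $\int\nabla f=\int fX=0$. Bochner's formula and \eqref{eq:moments} bound $\|f\|_4$, $\|\nabla f\|_4$ and $\|\nabla^2f\|_2$.

Put $Y=(h-\gamma)\nabla f$. By Lemma~\ref{lem:shape}, $\|hY\|_2\to0$. Since $\|\nabla h\|_4\to0$, integration by parts gives
\begin{align*}
 \|\nabla Y\|_2^2&=\int\bigl|(h-\gamma)\nabla^2f\bigr|^2+o(1)\\
 &=\int\ip{(h-\gamma)^2\nabla f}{(\lambda-\Ric)\nabla f}+o(1)\\
 &=(\lambda-1+\tfrac1n)\|Y\|_2^2+\|hY\|_2^2+o(1)=o(1).
\end{align*}
By \eqref{eq:DY}, $\|DY\|_2\to0$. Since $\int\nabla f=0$, inequality \eqref{eq:poincare} gives $\int\ip Y{\nabla f}\to0$. Hence
\[
 \|Y\|_2^2=\int\ip{hY}{\nabla f}-\gamma\int\ip Y{\nabla f}\longrightarrow0.
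\]

Thus $h\nabla f=\gamma\nabla f+o(1)$ in $L^2$. It follows that
\begin{gather*}
 \int|\nabla^2f|^2=\lambda^2-(1-\tfrac1n)\lambda+\|h\nabla f\|_2^2\longrightarrow\gamma^2,\\
 \int f\ip h{\nabla^2f}=-\int\ip{h\nabla f}{\nabla f}\longrightarrow-\gamma,\qquad
 \int Sf^2\longrightarrow1.
\end{gather*}
Therefore $\|\nabla^2f+\gamma fh\|_2\to0$. By \eqref{eq:DY}, the function $U=\nabla f-\gamma f\nu$ satisfies $\|DU\|_2\to0$. Using \eqref{eq:poincare} and $\int\nabla f=0$ once more, we get $\lambda=\int\ip U{\nabla f}\to0$, a contradiction.

\smallskip
\noindent\emph{Step 2: comparison of $\mathcal K$ and $\mathcal L$.}
Let $P$ be the orthogonal projection onto $\mathcal L$. By Step~1, every smooth $\phi$ satisfies
\begin{equation}\label{eq:resolvent}
 \|\phi-P\phi\|_2\le C\|(\Delta+1)\phi\|_{-1}.
\end{equation}
If $f\in\mathcal K$, then $(\Delta+1)f=-\sigma f$, and $\|f\|_4\le C\|f\|_2$ by \eqref{eq:moments}. Hence
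\[
 \|f-Pf\|_2\le C\|\sigma\|_4\|f\|_2=o(1)\|f\|_2
\]
uniformly in $f\in\mathcal K$. So $P:\mathcal K\to\mathcal L$ is injective. It is onto because the dimensions agree, by Lemma~\ref{lem:basic}. Thus every unit vector of $\mathcal L$ is within $o(1)$ of $\mathcal K$. For $\phi\perp\mathcal K$ this gives $\|P\phi\|_2\le\frac12\|\phi\|_2$, and the lemma follows from \eqref{eq:resolvent}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:average}}]
Let $\ell$ be the largest eigenvalue of $\Delta+\sigma$, and let $w>0$ be its eigenfunction with $\|w\|_2=1$. Then $\ell\ge\int\sigma\ge0$, and $\|w\|_8\le C$ by \eqref{eq:moments}. From
\[
 \ell+\|\nabla w\|_2^2=\int\sigma w^2\longrightarrow0
\]
and \eqref{eq:poincare}, we get $\|w-1\|_4\to0$. By \eqref{eq:mean},
\[
 \ell\int w=\int\sigma+\int\sigma(w-1)=o(\sqrt\E),
\]
so $\ell=o(\sqrt\E)$.

Put $v=w-\sigma/2$. By \eqref{eq:simons},
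\[
 \Delta v=\ell w-\sigma(w-1)-|\nabla h|^2+\sigma^2.
\]
By \eqref{eq:small}, the right side is $o(\sqrt\E)$ in $L^2$. Since $\lambda_1\ge1/2$, we obtain
\begin{equation}\label{eq:v}
 \bigl\|\nabla w-\tfrac12\nabla S\bigr\|_2=\|\nabla v\|_2=o(\sqrt\E).
\end{equation}

Now consider the $\R^N$-valued function
\[
 W=(\Delta+S)(wX)=\ell wX+2\nabla w.
\]
Its components are orthogonal to $\mathcal K$, because $\Delta+S$ is self-adjoint and annihilates $\mathcal K$. Since $X\perp\nabla w$ pointwise,
\[
 \|W\|_2^2=n\ell^2+4\|\nabla w\|_2^2.
\]
We estimate $\Delta+1$ on the two terms of $W$. For the first,
\[
 \|(\Delta+1)(\ell wX)\|_2\le\ell\sqrt n\,\|(\ell-\sigma)w\|_2+2\ell\|\nabla w\|_2=o(1)\|W\|_2.
\]
For the second, \eqref{eq:gradient} and $\Delta w=(\ell-\sigma)w$ give
\begin{align*}
 (\Delta+1)\nabla w={}&2\nabla v+(\ell-\sigma-\tfrac2n)\nabla w-(w-1)\nabla S\\
 &-\tfrac2n(\ell-\sigma)wX+2\dv(h\nabla w\otimes\nu).
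\end{align*}
The first four terms are $o(\sqrt\E)$ in $L^2$, by \eqref{eq:small}, \eqref{eq:v} and $|X|=\sqrt n$. The last has $\|\cdot\|_{-1}$-norm at most $2\|h\nabla w\|_2$, which is $o(\sqrt\E)$ by \eqref{eq:shape} and \eqref{eq:v}.

Apply Lemma~\ref{lem:coercive} to each component of $W$ and sum the squares. We get
\[
 \|W\|_2\le o(1)\|W\|_2+o(\sqrt\E).
\]
Hence $\|\nabla w\|_2=o(\sqrt\E)$, and $\|\nabla S\|_2^2=o(\E)$ by \eqref{eq:v}. Then \eqref{eq:shape} gives $\E=o(\E)$, which is impossible since $\E>0$. This proves the bound for the average of $S$. The eigenvalue bound follows by testing with a constant function.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
Suppose that \eqref{eq:main-spectral} fails for some $\varepsilon>0$. In our normalization this means $\sigma\le\lambda_1-\varepsilon$. Since $\lambda_1\le1$, we may take $\Lambda=2$. By the min--max principle, all eigenvalues of $\Delta+\sigma$ except the largest are at most $\max\sigma-\lambda_1\le-\varepsilon$.

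Choose $\eta>0$ with $2\eta<\min\{\varepsilon,c(2)\}$, where $c(2)$ is the constant of Theorem~\ref{thm:average}. For large $n$, Proposition~\ref{prop:eigenvalue} gives an eigenvalue in $[-2\eta,2\eta]$. It must be the largest one. Hence $\int\sigma\le2\eta<c(2)$, contrary to Theorem~\ref{thm:average}. This proves \eqref{eq:main-spectral}.

Finally, suppose that $S\le3/2$. For large $n$, Lemma~\ref{lem:lambda} with $\Lambda=2$ gives $\lambda_1\ge\frac12+c$. Then \eqref{eq:main-spectral} with $\varepsilon=c$ gives $S_{\max}>3/2$, a contradiction. This proves \eqref{eq:main}.
\end{proof}

\appendix

\section{Proof of Propositions~\ref{prop:twopoint} and~\ref{prop:entropy}}\label{sec:appendix}

\subsection{The two-point inequality}\label{subsec:twopoint}

In this subsection we work on the unit sphere, where $\Delta x=-nx$ and $\Delta h=(n-S)h$. Define
\[
 k(x)=\sup_{y\in M\setminus\{x\}}\frac{\ip{\nu(x)}y}{1-\ip xy}.
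\]
The quotient is smooth off the diagonal, because $M$ is embedded. For $y=\exp_x(sv)$ with $|v|=1$, it extends smoothly in $(x,v,s)$ to $s=0$, with value $h(v,v)$. Thus $kg-h\ge0$, and $k$ is locally the maximum of a compact family of functions bounded in $C^2$. It follows that $k$ is Lipschitz and semiconvex. In particular, $k$ has a second-order expansion almost everywhere, and the singular part of its distributional Laplacian is nonnegative.

\begin{lemma}\label{lem:inscribed}
At every point where $k$ has a second-order expansion, and for every tangent vector $\xi$,
\begin{equation}\label{eq:inscribed}
 \Delta k+(S-n)k\ge4\ip{\nabla k}\xi-2(kg-h)(\xi,\xi).
\end{equation}
\end{lemma}
\begin{proof}
The function $Z(x,y)=k(x)(1-\ip xy)-\ip{\nu(x)}y$ is nonnegative. Choose a principal frame $e_i$ at $x$, and write $k_i=\nabla_ik$.

\smallskip
\noindent\emph{Case 1: $Z(x,y)=0$ for some $y\ne x$.}
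Put $d=1-\ip xy$ and $y_i=\ip y{e_i}$. The first derivatives of $Z$ vanish at $(x,y)$, so
\[
 k_id=(k-\kappa_i)y_i,\qquad kx+\nu(x)\perp T_yM.
\]
The reflection that exchanges $x$ and $y$ fixes $kx+\nu(x)$, since $Z(x,y)=0$. It therefore maps $T_xM$ onto $T_yM$. The images $\bar e_i=e_i+y_i(x-y)/d$ satisfy $\ip x{\bar e_i}=y_i$ and $\ip{e_i}{\bar e_i}=1-y_i^2/d$. Using minimality at both points, we compute
\begin{align*}
 \Delta_xZ&=d\,\Delta k-2\sum_ik_iy_i+nk(1-d)+Skd,\\
 \Delta_yZ&=nk,\\
 \sum_i\partial_{e_i}\partial_{\bar e_i}Z&=-\sum_ik_iy_i-\sum_i(k-\kappa_i)\Bigl(1-\frac{y_i^2}d\Bigr)=-nk.
\end{align*}
The sum of the second derivatives of $Z$ in the directions $(e_i,\bar e_i)$ is nonnegative. With $\zeta=\sum_iy_ie_i/d$, this says
\[
 \Delta k+(S-n)k\ge2\ip{\nabla k}\zeta,\qquad \nabla k=(k-h)\zeta.
\]
Now \eqref{eq:inscribed} follows from $(kg-h)(\zeta-\xi,\zeta-\xi)\ge0$.

\smallskip
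\noindent\emph{Case 2: the supremum is attained only in the limit $y\to x$.}
Then $k(x)$ is the largest principal curvature, say $\kappa_1$. Along the geodesic $y(s)=\exp_x(se_1)$,
\[
 0\le Z(x,y(s))=-\tfrac16h_{111}s^3+O(s^4),
\]
so $h_{111}=0$. Extend $e_1$ to a field $Y$ such that, at $x$, $\nabla_1Y=\xi$ and $\nabla_jY=0$ for $j>1$. The nonnegative function $(kg-h)(Y,Y)$ vanishes at $x$. Its gradient gives $k_j=h_{11j}$ for all $j$, and in particular $k_1=0$. Its Laplacian gives
\[
 0\le\Delta k-(n-S)k-4\sum_jh_{11j}\xi_j+2(kg-h)(\xi,\xi).
\]
This is \eqref{eq:inscribed}.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:twopoint}}]
Let $k_+$ and $k_-$ be the functions defined by $\nu$ and $-\nu$, and put $\rho=k_++k_-$. Both $k_\pm$ are nonnegative, since $\tr h=0$. If both vanished at a point $x$, then $M$ would lie in the equator $\nu(x)^\perp$. Hence $\rho>0$.

Add the two inequalities \eqref{eq:inscribed} with the same vector $\xi=\nabla\rho/\rho$. The terms $\pm h(\xi,\xi)$ cancel, and we obtain
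\[
 \Delta\rho+(S-n)\rho\ge\frac{2|\nabla\rho|^2}\rho.
\]
This holds almost everywhere, and hence in the sense of distributions. Testing with $\phi^2/\rho$ gives
\[
 \int(S-n)\phi^2\ge\int\bigl(2\phi\ip{\nabla\phi}{\nabla\log\rho}+\phi^2|\nabla\log\rho|^2\bigr)\ge-\int|\nabla\phi|^2.
\]
Dividing by $n$ gives the normalized statement.
\end{proof}

\subsection{The entropy inequality}\label{subsec:entropy}

We return to the sphere of radius $\sqrt n$. We shall bound a mutual information by a Fisher information through the logarithmic Sobolev inequality. This device is standard in statistics; see, for example, \cite{ALPC}. Here the covariance of the noise is enlarged along the image of $V$.

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:entropy}}]
Put
\[
 \Sigma=I+bVV^{\mathsf T},\qquad q=\ip V{\Sigma^{-1}V},\qquad t^2=256\log N.
\]
For $x\in M$, let $p(x,\cdot)$ be the Gaussian density on $\R^N$ with mean $tF(x)$ and covariance $\Sigma(x)$. Let $\mu$ be the normalized volume of $M$, and put $\bar p(y)=\int p(\cdot,y)$. Consider the probability measures
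\[
 \mathbb P=p(x,y)\,d\mu\,dy,\qquad \mathbb Q=\bar p(y)\,d\mu\,dy
\]
on $M\times\R^N$. Their relative entropy is
\[
 \mathcal I=\int_{\R^N}\Ent p(\cdot,y)\,dy.
\]

\smallskip
\noindent\emph{Step 1: an upper bound for $\mathcal I$.}
The formula for the Fisher information of a Gaussian family gives, at each point of $M$,
\[
 \int_{\R^N}\frac{|\nabla_xp|^2}p\,dy
 =t^2q+\frac12\sum_k\bigl|\Sigma^{-1/2}(\partial_k\Sigma)\Sigma^{-1/2}\bigr|^2.
\]
We have $\partial_k\Sigma=b(H_kV^{\mathsf T}+VH_k^{\mathsf T})$, where $H_k$ has rows $\nabla_k\nabla F_i$. Also $|\Sigma^{-1/2}|_{\rm op}\le1$ and $|\Sigma^{-1/2}V|_{\rm op}\le b^{-1/2}$. The last term of the formula is therefore at most $2b|\nabla^2F|^2$. Apply \eqref{eq:LSI} to $p(\cdot,y)$, integrate in $y$, and use \eqref{eq:Fbounds}. This gives
\begin{equation}\label{eq:Iupper}
 \mathcal I\le128\log N\int q+Cb.
\end{equation}

\smallskip
\noindent\emph{Step 2: a lower bound for $\mathcal I$.}
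Define
\[
 A=\Bigl\{(x,y):\ |F(x)|\ge\tfrac12,\ \ \ip y{F(x)/|F(x)|}\ge\tfrac t4\Bigr\}.
\]
By \eqref{eq:Fbounds} and the Paley--Zygmund inequality, $\mu(|F|\ge\frac12)\ge2c_1$ for some $c_1=c_1(\Lambda)>0$. At such a point $x$, the Gaussian variable in the definition of $A$ has mean at least $t/2$. Hence $\mathbb P(A)\ge c_1$.

Under $\mathbb Q$, the variable $y$ has law $p(x',\cdot)$, where $x'$ has law $\mu$ and is independent of $x$. Fix a unit vector $\omega\in\R^N$, and put $f=\ip F\omega$. Given $x'$, the variable $\ip y\omega$ is Gaussian with mean $tf(x')$ and variance $1+b|\nabla f(x')|^2$. Moreover,
\[
 \int f^2=\frac1N,\qquad \int|\nabla f|^2=\int Sf^2\le\frac\Lambda N.
\]
Outside a set of $x'$ of measure at most $(64+b\Lambda)/N$, the mean is therefore at most $t/8$ and the variance is at most $2$. For those $x'$, the probability that $\ip y\omega\ge t/4$ is at most $e^{-t^2/256}=1/N$. Thus $\mathbb Q(A)\le(65+b\Lambda)/N$.

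Relative entropy does not increase when we pass to the partition $\{A,A^c\}$. For large $N$ we obtain
\begin{equation}\label{eq:Ilower}
 \mathcal I\ge\mathbb P(A)\log\frac1{\mathbb Q(A)}-\log2
 \ge c_1\log\frac N{65+b\Lambda}-\log2.
\end{equation}

Combine \eqref{eq:Iupper} and \eqref{eq:Ilower}, and divide by $\log N$. For fixed $b$ and all large $N$, this gives $\int q\ge c_1/256$.
\end{proof}

\end{document}
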